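\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{ques}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dH}{\mathrm{dH}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caU}{\mathcal{U}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\hG}{\widehat{G}}

\begin{document}

\title{Non-discrete Poincar\'e duality groups}
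\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a totally disconnected locally compact group can satisfy Poincar\'e duality over a field in which the orders of its compact subgroups are invertible, without being compact-by-discrete. Over every field of characteristic $\ell\geq 7$ there is a non-discrete, compactly generated, simple Poincar\'e duality group of dimension $4$. Moreover, if $\ell$ is any prime of odd order modulo an odd prime $p$, then every compactly generated group with an open pro-$p$ subgroup is the quotient of a hyperbolic Poincar\'e duality group of dimension $4$ over $\F_\ell$ by a discrete normal subgroup. The proofs combine surgery on $3$-manifolds with reflection groups and actions on trees.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
In \cite{CW} I.~Castellano and Th.~Weigel extended the duality groups of R.~Bieri and B.~Eckmann (cf. \cite{BE}) to totally disconnected locally compact (= t.d.l.c.) groups. Their main examples are semi-simple groups over local fields and topological Kac-Moody groups. These act on thick buildings, and their dualizing modules have infinite dimension. Among discrete duality groups the central role is played by the opposite extreme, the \emph{Poincar\'e duality groups}, whose dualizing module has dimension $1$. This paper is concerned with the question whether such groups exist beyond the discrete case.

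Let $k$ be a field, and let $G$ be a t.d.l.c. group with a compact open subgroup whose order is not divisible by the characteristic of $k$. This is the situation in which the theory of \cite{CW}, written for $k=\Q$, applies. We call $G$ a \emph{Poincar\'e duality group of dimension $n$ over $k$}, if
\begin{itemize}
\item[(i)] the trivial module $k$ has a resolution of finite length by finitely generated projective discrete $k[G]$-modules;
\item[(ii)] $\dH^j(G,\caC_c(G,k))$ vanishes for $j\neq n$ and has dimension $1$ for $j=n$.
\end{itemize}
Here $\dH^\bullet$ denotes discrete cohomology, and $\caC_c(G,k)$ is the module of locally constant functions with compact support. Small compact open subgroups of $G$ have no higher cohomology over $k$, so this is a property of the large scale geometry of $G$. It differs in nature from the mod $p$ duality of $p$-adic Lie groups (cf. \cite{La}), which is carried by the compact open subgroups.

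The obvious examples are \emph{compact-by-discrete}, i.e., they have a compact open normal subgroup. There are good reasons to expect no others. If $G$ acts simplicially with compact open stabilizers on a connected triangulated homology manifold, then the pointwise stabilizer of a top-dimensional simplex acts trivially, and $G$ is compact-by-discrete. The same conclusion for a hyperbolic group whose boundary is a sphere follows from the Hilbert-Smith conjecture (cf. \cite{MSSW}). This conjecture was proved in dimension $3$ by J.~Pardon (cf. \cite{Pa}), and a proof in all dimensions is given in the recent preprint \cite{OAI}. We are not aware of an earlier example, over any field, which satisfies the definition above and is not compact-by-discrete.

We show that in positive characteristic such groups exist, and that they can be simple. For a prime $\ell$ put
\begin{equation}
\caP(\ell)=\{\,p\mid \text{$p\neq\ell$ an odd prime, $\ell$ has odd order in $(\Z/p\Z)^\times$}\,\}.
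\end{equation}
This set is infinite (cf. \S\ref{ss:primes}). E.g., $3\in\caP(7)$ and $7\in\caP(2)$.

\begin{thmA}
Let $k$ be a field of characteristic $\ell\geq 7$, and let $p\in\caP(\ell)$. Then there exists a non-discrete, compactly generated, abstractly simple t.d.l.c. group with an open pro-$p$ subgroup which is a Poincar\'e duality group of dimension $4$ over $k$.
\end{thmA}

The second theorem shows that, as long as only primes in $\caP(\ell)$ occur, Poincar\'e duality puts no restriction on the local structure of a compactly generated group.

\begin{thmB}
Let $k$ be a field of characteristic $\ell>0$, and let $G$ be a compactly generated t.d.l.c. group with an open pro-$\caP(\ell)$ subgroup. Then $G$ is the quotient of a hyperbolic Poincar\'e duality group $\hG$ of dimension $4$ over $k$ by a discrete torsion-free normal subgroup.
\end{thmB}

In particular, $\hG$ is locally isomorphic to $G$, and it has no non-trivial compact normal subgroup if $G$ has none. For $p\in\caP(\ell)$ the theorem applies to semi-simple groups over local fields of residue characteristic $p$, to topological Kac-Moody groups over finite fields of characteristic $p$, and to non-unimodular groups like $\Q_p\rtimes\Z$. Every odd prime $p$ is covered by infinitely many $\ell$, e.g., by all $\ell\equiv1\bmod p$. Products with $\Z^{n-4}$ give non-discrete examples in all dimensions $n\geq4$.

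A finitely generated group is \emph{graphically discrete} in the sense of \cite{MSSW}, if every connected locally finite graph on which it acts geometrically has a compact-by-discrete automorphism group. By \cite{MSSW}, this holds for hyperbolic groups with boundary $S^3$. The mod $\ell$ analogue fails.

\begin{corC}
Let $\ell$ be a prime, and let $p\in\caP(\ell)$. Then there exists a discrete, torsion-free, hyperbolic Poincar\'e duality group of dimension $4$ over $\F_\ell$ which is not graphically discrete. Its boundary is an $\F_\ell$-homology $3$-manifold on which every second countable pro-$p$ group acts continuously and faithfully.
\end{corC}

All three results rest on one construction. Let $N$ be a closed oriented aspherical $3$-manifold. For $p\in\caP(\ell)$ we find an $\F_\ell$-acyclic $3$-manifold $L$ on which $\pi_1(N)\times\Z/p\Z$ acts \emph{freely} and cocompactly (cf. Thm.~\ref{thm:L}). The mapping cylinder of $L\to\tN$ cannot be distinguished from a product by mod $\ell$ cohomology, but $\Z/p\Z$ acts freely on one of its ends and trivially on the other. Thus, in a space assembled from such cylinders and from manifolds, an automorphism may fix a large region without being the identity.

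The construction of $L$ is an elementary instance of homology surgery (cf. \cite{CS}). Behind it lies the well-known fact that there are no surgery obstructions over a product of two rings which are exchanged by the involution. The spaces are assembled by M.W.~Davis' reflection method (cf. \cite{D83}, \cite{D08}), which J.~Fowler and G.~Avramidi have applied to rationally acyclic manifolds (cf. \cite{Fo}, \cite{Av}). The simple group is modelled on the universal groups of M.~Burger and S.~Mozes and of S.M.~Smith (cf. \cite{BuM}, \cite{Sm}), and its simplicity is proved by an argument of J.~Tits (cf. \cite{Ti}).

The case $k=\Q$ is not settled here. A signature obstruction prevents the existence of $L$ in characteristic $0$ (cf. Remark~\ref{rem:char0} and Question~\ref{q:Q}).

\section{Discrete cohomology in positive characteristic}
\label{s:prel}
Throughout the paper $k$ is a field of characteristic $\ell>0$. Unless stated otherwise, homology and cohomology with compact support have coefficients in $k$. We write $H_c^\bullet(X)=k[n]$, if $H_c^j(X)$ vanishes for $j\neq n$ and has dimension $1$ for $j=n$. Manifolds and their submanifolds are piecewise linear.

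\subsection{A criterion for Poincar\'e duality}
An action of a t.d.l.c. group on a locally finite CW-complex will be called \emph{geometric}, if it permutes the cells with finitely many orbits, and the stabilizer of each cell is compact, open and fixes the cell pointwise. The following is the analogue of \cite[Thm.~6.7]{CW}.

\begin{fact}
\label{fact:crit}
Let $G$ act geometrically on a contractible complex $X$, and suppose that the orders of the cell stabilizers are prime to $\ell$. If $H_c^\bullet(X)=k[n]$, then $G$ is a compactly generated Poincar\'e duality group of dimension $n$ over $k$.
\end{fact}

\begin{proof}
As $X$ is connected, $G$ is compactly generated. If $\caO$ is a compact open subgroup of order prime to $\ell$, averaging shows that the functor of $\caO$-fixed points is exact on discrete modules, i.e., $k[G/\caO]$ is projective. Hence the cellular chain complex $C_\bullet(X)$ is a resolution as in (i). Evaluation at $1\in G$ identifies $\Hom_G(k[G/\caO],\caC_c(G,k))$ with the finitely supported functions on $G/\caO$. Therefore $\Hom_G(C_\bullet(X),\caC_c(G,k))$ is the complex of finitely supported cellular cochains of $X$.
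\end{proof}

\subsection{The set $\caP(\ell)$}
\label{ss:primes}
For odd primes $r$ the numbers $1+\ell+\cdots+\ell^{r-1}$ are odd and pairwise coprime, and their prime divisors lie in $\caP(\ell)$. Thus $\caP(\ell)$ is infinite. For a group algebra let $y\mapsto\bar y$ denote the involution induced by inversion.

\begin{fact}
\label{fact:idem}
Let $F$ be a group of order $p\in\caP(\ell)$, and let $e_0=p^{-1}\sum_{g\in F}g$. Then there is a decomposition $1=e_0+e_++e_-$ into orthogonal idempotents of $\F_\ell[F]$ satisfying $\bar e_+=e_-$.
\end{fact}

\begin{proof}
The primitive idempotents other than $e_0$ correspond to the cosets of $\langle\ell\rangle$ in $(\Z/p\Z)^\times$, and the involution multiplies them by $-1$. As $-1\notin\langle\ell\rangle$, they are exchanged in pairs. Let $e_+$ be the sum of one idempotent from each pair.
\end{proof}

\section{Acyclic $3$-manifolds}
\label{s:L}
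In this section $k=\F_\ell$. We fix a closed oriented aspherical $3$-manifold $N$ with universal cover $\tN$, and a group $F$ of order $p\in\caP(\ell)$. Put
\begin{equation}
\Theta=\pi_1(N),\qquad H=\Theta\times F,\qquad R=k[H].
\end{equation}
The idempotents of Fact~\ref{fact:idem} are central in $R$. Hence every left $R$-module decomposes as $M=M_0\oplus M_+\oplus M_-$, and $R=R_0\times R_+\times R_-$.

\subsection{$H$-manifolds}
An \emph{$H$-manifold} is a connected oriented $3$-manifold $L$ with a free, properly discontinuous, cocompact action of $H$ preserving the orientation. As $H$ is finitely presented, $H_1(L)$ is a finitely generated $R$-module.

An \emph{$H$-link} is a finite family of oriented knots $K_1,\ldots,K_a$ in $L$ whose translates $hK_j$ are pairwise disjoint. By general position in $L/H$, every finite family of classes in $H_1(L)$ is represented by an $H$-link. Exteriors, surgeries and connected sums are always taken equivariantly, so surgery on a framed $H$-link yields another $H$-manifold.

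\begin{lem}
\label{lem:pair}
For an $H$-manifold $L$ the intersection numbers define a bijection
\begin{equation}
H_2(L)\longrightarrow\Hom_R(H_1(L),R),\qquad x\longmapsto\Big(z\mapsto\sum_{h\in H}(hx\cdot z)\,h\Big).
\end{equation}
\end{lem}

\begin{proof}
Under Poincar\'e duality $H_2(L)\simeq H^1_c(L)=H^1(L/H,R)$ this is the middle map in the exact sequence
\[
H^1(H,R)\longrightarrow H^1(L/H,R)\longrightarrow\Hom_R(H_1(L),R)\longrightarrow H^2(H,R)
\]
of the covering $L\to L/H$. One has $H^j(H,R)\simeq H_c^j(\tN)=0$ for $j=1,2$.
\end{proof}

\subsection{A surgery move}

\begin{lem}
\label{lem:move}
Let $K_1,\ldots,K_a$ be a framed $H$-link in an $H$-manifold $L$, with exterior $E$, meridians $\mu_j$ and longitudes $\lambda_j$. Let $y\in R$. Then there exists an $H$-manifold $L'$ such that
\begin{equation}
\label{eq:move}
H_1(L')\simeq\big(H_1(E)\oplus R^a\big)\big/\big\langle\,\lambda_j+\bar y\,\nu_j,\ y\,\mu_j\mid 1\leq j\leq a\,\big\rangle,
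\end{equation}
where $\nu_1,\ldots,\nu_a$ is the standard basis of $R^a$.
\end{lem}

\begin{proof}
Lift $y$ to $\sum_h y_h h\in\Z[H]$. For every $j$ and $h$ take $|y_h|$ small discs transverse to $hK_j$, oriented according to the sign of $y_h$. Join the discs belonging to $j$ by thin bands to a single oriented disc $D_j$. By general position in $L/H$, we may assume that the translates of the $D_j$ are pairwise disjoint and that the bands miss the link. Then $D_j\cdot hK_j=y_h$, and $D_j$ misses $hK_i$ for $i\neq j$.

Frame $c_j=\partial D_j$ by $D_j$, and let $L'$ be obtained by surgery on all $K_j$ and all $c_j$. Let $E'$ be the exterior of this larger link. The kernel of the surjection $H_1(E')\to H_1(E)$ is generated by the meridians $\nu_j$ of the $c_j$. The $R$-linear maps
\[
\phi_j\colon H_1(E')\longrightarrow R,\qquad \phi_j(z)=\sum_{h\in H}(hD_j\cdot z)\,h,
\]
satisfy $\phi_j(\nu_i)=\delta_{ij}$ for suitable orientations. Together with the map to $H_1(E)$ they therefore give an isomorphism $H_1(E')\simeq H_1(E)\oplus R^a$.

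As $hD_j\cdot K_j=y_{h^{-1}}$, the longitude of $K_j$ corresponds to $\lambda_j+\bar y\nu_j$. The longitude of $c_j$ can be pushed off all the discs, and the punctured disc $D_j\cap E$ shows that it is homologous to $y\mu_j$ in $E$. Since $H_1(L')$ is the quotient of $H_1(E')$ by the longitudes, this yields the claim.
\end{proof}

\subsection{Existence of acyclic $H$-manifolds}

\begin{thm}
\label{thm:L}
There exists an $\F_\ell$-acyclic $H$-manifold.
\end{thm}

\begin{proof}
We first make $H_1$ a free $R$-module, and then kill a basis.

{\bf Step 1.} Let $L_0$ be the cover of the connected sum of $N$ with the lens space $L(p,1)$ which belongs to the canonical map $\Theta*F\to\Theta\times F$. Then $L_0/F$ is a connected sum of $\tN$ with lens spaces. As $p\neq\ell$, one has $H_1(L_0)_0=H_1(L_0/F)=0$.

Choose a framed $H$-link $K_1,\ldots,K_a$ generating $H_1(L_0)$, with $a$ even. Apply Lemma~\ref{lem:move} with $y=e_0+e_+$, so that $\bar y=e_0+e_-$, and call the result $L_1$. Over $R_0$ the relations in \eqref{eq:move} eliminate the $\nu_j$ and kill the $\mu_j$, which leaves $H_1(L_0)_0$. Over $R_+$ they kill the $\lambda_j$ and the $\mu_j$, which generate $H_1(E)$, and they do not involve the $\nu_j$. Hence
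\begin{equation}
H_1(L_1)_0=0,\qquad H_1(L_1)_+\simeq R_+^a.
\end{equation}

{\bf Step 2.} Let $C$ be the chain complex of an $H$-invariant triangulation of $L_1$, and let $C'$ be that of the dual cell decomposition. These are finite complexes of finitely generated free $R$-modules. Since the involution exchanges $e_+$ and $e_-$, the complex $C'_-$ is the dual of $C_+$ with the degrees reversed.

As $L_1$ is connected, $H_0(L_1)_\pm=0$. Thus the first differentials of $C_+$ and of $C'_-$ are split surjective, and therefore the third differential of $C_+$ is split injective. As $H_1(L_1)_+$ is free, the image of the second differential of $C_+$ is a direct summand as well. It follows that $C_+$ is chain homotopy equivalent to its homology, and that $H_2(L_1)_+$ is finitely generated and projective. The closed $3$-manifold $L_1/H$ has Euler characteristic $0$, so $H_2(L_1)_+$ and $H_1(L_1)_+$ have the same class in $K_0(R_+)$. Since $H_1(L_1)_-$ is the dual of $H_2(L_1)_+$, there exists $b\geq0$ such that
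\begin{equation}
H_1(L_1)_-\oplus R_-^b\simeq R_-^{a+b}.
\end{equation}

{\bf Step 3.} A connected sum with $S^1\times S^2$ along an orbit of small balls adds a summand $R$ to $H_1$. For a $0$-framed unknot in a small ball one has $H_1(E)=H_1(L)\oplus R\mu$ and $\lambda=0$. Hence Lemma~\ref{lem:move}, applied to this knot with $y=1-e_0$, adds a summand $R_0^2$. Performing the first operation $b$ times and the second $a/2$ times turns $L_1$ into an $H$-manifold $L_2$ with $H_1(L_2)\simeq R^{r}$, where $r=a+b$.

{\bf Step 4.} Represent a basis of $H_1(L_2)$ by an $H$-link with exterior $E$. In the exact sequence
\[
H_2(L_2)\longrightarrow H_2(L_2,E)\longrightarrow H_1(E)\longrightarrow H_1(L_2)\longrightarrow0
\]
one has $H_2(L_2,E)\simeq R^r$, and the first map records the intersection numbers with the components of the link. By Lemma~\ref{lem:pair} it is surjective. Hence $H_1(E)\simeq H_1(L_2)$, and the longitudes of any framing generate $H_1(E)$. Surgery yields an $H$-manifold $L$ with $H_1(L)=0$. By Lemma~\ref{lem:pair} one has $H_2(L)=0$, and $H_3(L)=0$ as $L$ is not compact.
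\end{proof}

For the rest of the paper $L$ denotes an acyclic $H$-manifold. Let $H$ act on $\tN$ through $\Theta$. A cellular map $L/H\to N$ inducing $\pi_1(L/H)\to H\to\Theta$ lifts to a proper $H$-equivariant map
\begin{equation}
\label{eq:f}
f\colon L\longrightarrow\tN.
\end{equation}
The chain complexes of $L$ and $\tN$ are finite free resolutions of $k$ over $k[\Theta]$, so $f$ induces a chain homotopy equivalence between them. Applying $\Hom_{k[\Theta]}(-,k[\Theta])$ shows that $f$ induces an isomorphism on $H_c^\bullet$. In particular, $f$ is surjective. These properties persist over every field of characteristic $\ell$.

\begin{rem}
\label{rem:char0}
Theorem~\ref{thm:L} has no rational analogue. Suppose that $N=T^3$ and that $L$ is a $\Q$-acyclic $H$-manifold. Then the map $L/H\times S^1\to T^4$ has non-zero degree. On the other hand, for a non-trivial character $\chi$ of $F$, the cohomology of $L/H\times S^1$ twisted by $\chi\theta$ vanishes for all unitary characters $\theta$ of $\Z^4$. This is impossible, since the corresponding family of signature operators has non-zero index by G.~Lusztig's computation (cf. \cite{Lu}).
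\end{rem}

\section{Pseudo-balls}
\label{s:balls}

\subsection{Definition and first examples}
Let $P$ be a locally compact space, and let $\partial P$ be a closed subset which is a $3$-manifold without boundary, possibly empty or disconnected. Put $P^\circ=P\setminus\partial P$. We call $P$ a \emph{pseudo-ball}, if
\begin{itemize}
\item[($B_1$)] $H_c^\bullet(P^\circ)=k[4]$;
\item[($B_2$)] $H_c^\bullet(P^\circ\cup D)=0$ for every contractible open subset $D$ of $\partial P$.
\end{itemize}
One has $H_c^\bullet(D)=k[3]$. Thus, given ($B_1$), condition ($B_2$) says that the connecting map $H^3_c(D)\to H^4_c(P^\circ)$ is non-zero. An inclusion $D'\subseteq D$ of such sets induces an isomorphism on $H^3_c$ which is compatible with the connecting maps. Hence it suffices to check ($B_2$) for one set $D$ in each component of $\partial P$.

\begin{lem}
\label{lem:collapse}
Let $V$ be an orientable $k$-acyclic $4$-manifold with boundary. Suppose that some of its boundary components are copies of $L$, and let $K$ be obtained by collapsing each of them to a copy of $\tN$ by the map \eqref{eq:f}. Let $\partial K$ be the image of $\partial V$. Then $K$ is a pseudo-ball.
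\end{lem}

\begin{proof}
As $K^\circ$ is the interior of $V$, ($B_1$) follows from Poincar\'e duality. For a $k$-acyclic open subset $D$ of $\partial V$, Lefschetz duality gives
\[
H_c^j(K^\circ\cup D)\simeq H_{4-j}(K^\circ\cup D,D)=0.
\]
This proves ($B_2$) for the components which are not collapsed. For the others, the five lemma shows that the proper map $K^\circ\cup L\to K^\circ\cup\tN$ induces an isomorphism on $H_c^\bullet$.
\end{proof}

We shall use the following consequence of the long exact sequence and of the continuity of $H_c^\bullet$.

\begin{fact}
\label{fact:filt}
Let $O$ be a locally compact space which is the union of open subsets $O_1\subseteq O_2\subseteq\cdots$. If $H_c^\bullet(O_m\setminus O_{m-1})=0$ for all $m\geq2$, then $H_c^\bullet(O)\simeq H_c^\bullet(O_1)$.
\end{fact}

\subsection{Trees of pseudo-balls}
Let $\caT$ be a countable tree, and let a pseudo-ball $P_v$ be given for every vertex $v$. For every edge $\{v,w\}$ glue $P_v$ to $P_w$ along subsets of their boundaries which are either closed $3$-balls or contractible boundary components. We assume that the gluing sets in each $P_v$ are disjoint and form a locally finite family. Let $X$ be the resulting space. Let $\partial X$ be what remains of the $\partial P_v$ after the interiors of the gluing sets, taken in $\partial P_v$, are removed.

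\begin{lem}
\label{lem:tree}
The space $X$ is a pseudo-ball. If the $P_v$ are contractible CW-complexes glued along subcomplexes, then $X$ is contractible.
\end{lem}

\begin{proof}
Enumerate the vertices as $v_1,v_2,\ldots$ such that every initial segment spans a subtree. Put $O_m=X^\circ\setminus\bigcup_{j>m}P_{v_j}$. Then $O_1=P_{v_1}^\circ$. For $m\geq2$ one has $O_m\setminus O_{m-1}=P_{v_m}^\circ\cup D_m$, where $D_m$ is the interior of the set along which $P_{v_m}$ is glued to its predecessors. Thus ($B_1$) follows from Fact~\ref{fact:filt}.

Every component of $\partial X$ contains an open ball $D$ which lies in some $\partial P_v$ and misses the gluing sets. Choose $v_1=v$ and filter $X^\circ\cup D$ by the sets $O_m\cup D$. This gives ($B_2$). The last statement holds since each $P_{v_m}$ is attached along a contractible subcomplex.
\end{proof}

\subsection{Reflections}
\label{ss:refl}
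Let $K$ be a pseudo-ball, and let $\Sigma$ be a union of components of $\partial K$, triangulated with a countable vertex set $S$. Let $(W,S)$ be a Coxeter system with \emph{nerve} $\Sigma$, i.e., a non-empty set $T\subseteq S$ generates a finite subgroup $W_T$ if, and only if, $T$ is a simplex. The \emph{mirror} $K_s$ is the closed star of $s\in S$ in the barycentric subdivision of $\Sigma$. For $x\in K$ put $S(x)=\{\,s\mid x\in K_s\,\}$, and let
\begin{equation}
\caU(W,K)=(W\times K)/\!\sim,\qquad (w,x)\sim(w',x)\iff w^{-1}w'\in W_{S(x)}
\end{equation}
(cf. \cite[Chap.~5]{D08}). Its boundary is defined to be $W\times(\partial K\setminus\Sigma)$. If a group $\Gamma$ acts on $K$, preserving $\partial K$, the triangulation of $\Sigma$ and the Coxeter matrix, then $W\rtimes\Gamma$ acts on $\caU(W,K)$.

\begin{lem}
\label{lem:refl}
The space $X=\caU(W,K)$ is a pseudo-ball. If $K$ is a contractible CW-complex in which the mirrors are subcomplexes, then $X$ is contractible.
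\end{lem}

\begin{proof}
We use the filtration of \cite{D83}. For $w\neq1$ the set $\In(w)$ of all $s\in S$ such that $ws$ is shorter than $w$ is a simplex of $\Sigma$ (cf. \cite[Lemma~4.7.2]{D08}). Since every element has finitely many prefixes, we can enumerate $W$ as $1=w_1,w_2,\ldots$ such that $ws$ precedes $w$ whenever $s\in\In(w)$. Then $w$ is the last element of the coset $wW_{S(x)}$ if, and only if, $S(x)\subseteq\In(w)$. It is the first one if, and only if, $S(x)\cap\In(w)=\emptyset$.

Put $O_m=X^\circ\setminus\bigcup_{j>m}w_jK$. Then $O_1=K^\circ$, and for $m\geq 2$ and $T=\In(w_m)$ one has
\[
O_m\setminus O_{m-1}=w_m(K^\circ\cup D_T),\qquad D_T=\Sigma\setminus\textstyle{\bigcup_{s\notin T}K_s}.
\]
The union on the right is the full subcomplex of the barycentric subdivision spanned by the barycentres of the simplices not contained in $T$. Its complement $D_T$ is therefore open and deformation retracts to the simplex $T$. Now ($B_1$) follows from Fact~\ref{fact:filt}. In ($B_2$) we may assume, after translating by $W$, that $D\subseteq\partial K\setminus\Sigma$, and then use the sets $O_m\cup D$.

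Finally, $w_mK$ meets its predecessors in $w_m\bigcup_{s\in T}K_s$. All intersections of the $K_s$, $s\in T$, are cones. Hence their union is contractible, and so is $X$.
\end{proof}

\section{A simple Poincar\'e duality group}
\label{s:simple}
In this section $\ell\geq7$, $p\in\caP(\ell)$ and $N=T^3$. Thus $H=\Z^3\times F$. A boundary component which is a copy of $\tN$ will be called a \emph{wall}. We first construct a discrete group acting on a pseudo-ball which is generated by the pointwise stabilizers of the walls.

\subsection{The chamber}

\begin{prop}
\label{prop:chamber}
There exist a discrete group $\Gamma$ containing $H$ and a contractible pseudo-ball $K$ with a geometric action of $\Gamma$ such that
\begin{itemize}
\item[(a)] $\Gamma$ is the normal closure of $F$;
\item[(b)] $\partial K=\Sigma\sqcup(\Gamma\times_H\tN)$ for a connected $3$-manifold $\Sigma$;
\item[(c)] $\Gamma$ acts freely on the complement of the walls.
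\end{itemize}
\end{prop}

\begin{proof}
Let $A=H*\langle x\rangle$ and $B=\langle y\rangle*\langle z\rangle$, where $x,y,z$ have infinite order. In either free product, any finitely many elements of infinite order have conjugates which freely generate a free group. Indeed, one conjugates their axes or fixed vertices into pairwise disjoint half-trees of the Bass-Serre tree and applies ping-pong.

Let $g$ generate $F$, and let $\theta_1,\theta_2,\theta_3$ be a basis of $\Z^3$. Choose such conjugates $a_1,\ldots,a_6\in A$ and $b_1,\ldots,b_6\in B$ of
\[
gxgx^{-1},\ gxgx^{-1},\ \theta_1,\ \theta_2,\ \theta_3,\ x\qquad\text{and}\qquad y,\ z,\ y,\ y,\ y,\ y,
\]
respectively. Let $\Gamma=A*_CB$ be the amalgam over the free group $C$ of rank $6$ which identifies $a_j$ with $b_j$. Killing $F$ kills $a_1$ and $a_2$, hence $y$ and $z$, hence all $a_j$, and hence $A$. This shows (a).

Put $M=L/H$. Attach three orientable $1$-handles, representing $x,y,z$, to $M\times[0,1]$ along $M\times\{0\}$. The fundamental group of the new boundary component maps onto $A*B$. Attach six $2$-handles to this component along disjoint curves mapping to the elements $a_jb_j^{-1}$. The fundamental group of the resulting compact $4$-manifold maps onto $\Gamma$. Let $V$ be the associated cover.

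The preimage of $M\times\{1\}$ in $V$ is $\Gamma\times_HL$. Let $\Sigma$ be the rest of $\partial V$. Seen from $\Sigma$, the manifold $V$ is built from $2$- and $3$-handles, so $\Sigma$ is connected. Let $K$ be obtained from $V$ by collapsing the copies of $L$ by $f$. Then (b) and (c) hold.

Up to equivariant homotopy, $K$ arises from $\Gamma\times_H\tN$ by attaching free orbits of $1$-cells for $x,y,z$ and of $2$-cells for the relators $a_jb_j^{-1}$. This is homotopy equivalent to the tree of spaces for $A*_CB$ in which the space for $A$ is a tree of copies of $\tN$, and the spaces for $B$ and $C$ are their Cayley trees. Hence $K$ is contractible. As $L$ is $k$-acyclic, $V\to K$ induces an isomorphism in homology. Thus $V$ is $k$-acyclic, and $K$ is a pseudo-ball by Lemma~\ref{lem:collapse}.
\end{proof}

\subsection{The reflection group}
We choose $W$ such that $W\rtimes\Gamma$ is almost normally generated by $\Gamma$.

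\begin{prop}
\label{prop:cox}
There exist a $\Gamma$-invariant triangulation of $\Sigma$ and a $\Gamma$-invariant Coxeter system $(W,S)$ with nerve $\Sigma$ such that
\begin{itemize}
\item[(a)] the orders of the finite groups $W_T$ have no prime divisor greater than $5$;
\item[(b)] the normal closure of $\Gamma$ in $W\rtimes\Gamma$ is $W^+\rtimes\Gamma$, where $W^+$ is the subgroup of elements of even length.
\end{itemize}
\end{prop}

\begin{proof}
Choose a solid torus in $\Sigma/\Gamma$ whose core has non-trivial image in $\Gamma$. Triangulate $\Sigma/\Gamma$ such that this solid torus and one of its meridian discs are subcomplexes. Replace the cells in the interior of the solid torus by one $2$-cell, the meridian disc, and one $3$-cell. As the core does not lift to a loop, the induced cell structure on $\Sigma$ is regular. Its barycentric subdivision is a flag triangulation of $\Sigma$, and $\Gamma$ acts freely on the vertex set $S$. The barycentre $u$ of a lift of the new $3$-cell is adjacent to the barycentres $s\neq s'$ of two lifts of the meridian disc, and $s'\in\Gamma s$.

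We define invariant subsets $S_0\subset S_1\subset\cdots$ of $S$ and mark some edges. Put $S_0=\Gamma s$ and $S_1=S_0\cup\Gamma u$, and mark the orbit of $\{u,s\}$. Suppose that $i\geq1$ and $S_i\neq S$. Then there is a triangle $\{a,b,t\}$ with $a,b\in S_i$ and $t\notin S_i$. Otherwise $S_i$, which contains an edge, would contain a $3$-simplex, and then every $3$-simplex of the connected manifold $\Sigma$. Put $S_{i+1}=S_i\cup\Gamma t$ and mark the orbit of $\{t,a\}$. After finitely many steps $S_i=S$.

Since $\Gamma$ acts freely, each vertex outside $S_0$ has exactly one marked edge leading to an earlier stage, and no marked edge joins two vertices of the same stage. Hence the marked edges form a forest, and the edges $\{u,s'\}$ and $\{t,b\}$ remain unmarked.

Give the label $3$ to marked edges, $2$ to unmarked edges and $\infty$ to pairs of non-adjacent vertices. The Coxeter diagram of a simplex is a simply-laced forest with at most $4$ vertices. Its components are of type $A_1,\ldots,A_4$ or $D_4$. As the triangulation is flag, the nerve is $\Sigma$, and (a) holds.

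In the quotient of $W\rtimes\Gamma$ by the normal closure of $\Gamma$, generators in the same $\Gamma$-orbit are equal. Thus $s=s'$, and $(us)^3=(us')^2=1$ gives $u=s$. Inductively $a=b$, and $(ta)^3=(tb)^2=1$ gives $t=a$. So the quotient has order at most $2$, which yields (b).
\end{proof}

Subdivide $K$ equivariantly, away from the walls, so that the mirrors are subcomplexes. By Lemma~\ref{lem:refl}, $Y=\caU(W,K)$ is a contractible pseudo-ball. Its boundary consists of walls, and $W\rtimes\Gamma$ permutes them transitively with stabilizer $H$. Hence the subgroup
\begin{equation}
\Xi=W^+\rtimes\Gamma
\end{equation}
has two orbits of walls, with stabilizers $H$ and $H'=sHs^{-1}$ for some $s\in S$. Propositions~\ref{prop:chamber}(a) and \ref{prop:cox}(b) show that $\Xi$ is the normal closure of $F$ in $W\rtimes\Gamma$. Moreover, an element of $H\cap H'$ fixes the vertex $s$, and so is trivial. This proves the following.

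\begin{fact}
\label{fact:Xi}
The group $\Xi$ is generated by the pointwise stabilizers of the walls of $Y$. No non-trivial element of $\Xi$ preserves every wall.
\end{fact}

\subsection{The group $G$}
Let $Q$ be the fundamental group of the product of a circle with the exterior of the trefoil knot, and let $Z$ be the universal cover of this $4$-manifold. Then $Z$ is contractible. The boundary subgroup $\Z^3$ injects into $Q$, so the boundary of $Z$ consists of walls. Since a knot group is the normal closure of a meridian, $Q$ is the normal closure of $\Z^3$. By Lemma~\ref{lem:collapse}, with nothing collapsed, $Z$ is a pseudo-ball. We give it a $Q$-invariant triangulation extending that of its walls, and let $Q\times F$ act on it through $Q$.

Let $\caT$ be the Bass-Serre tree of the amalgam
\begin{equation}
\Lambda=(Q\times F)*_H\Xi*_{H'}(Q\times F).
\end{equation}
The edges at a vertex of $\caT$ correspond to the walls of $Y$ or of $Z$. Let $X$ be the associated tree of copies of $Y$ and $Z$, glued along walls. These copies will be called \emph{pieces}. By Lemma~\ref{lem:tree}, $X$ is a contractible pseudo-ball with empty boundary, i.e.,
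\begin{equation}
\label{eq:X}
H_c^\bullet(X)=k[4].
\end{equation}
Let $G$ be the group of all homeomorphisms of $X$ which agree on each piece with some element of $\Lambda$. It carries the topology of pointwise convergence on the set of cells.

\begin{prop}
\label{prop:G}
The group $G$ is a non-discrete t.d.l.c. group with an open pro-$p$ subgroup. It acts geometrically on $X$, and the orders of the cell stabilizers are prime to $\ell$. Its action on $\caT$ is faithful.
\end{prop}

\begin{proof}
Let $\caO$ be the stabilizer of a vertex of $X$ lying in a wall. As $\Z^3$ acts freely on $\tN$, the open subgroup $\caO$ fixes this wall pointwise. An element of $G$ fixing a wall pointwise agrees on each adjacent piece with an element of the corresponding conjugate of $F$. By induction, $\caO$ induces a finite $p$-group on every finite, connected, $\caO$-invariant union of pieces containing the wall, and these unions exhaust $X$. A compatible family of such restrictions defines an element of $\caO$. Thus $\caO$ is a pro-$p$ group.

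The stabilizer of an arbitrary cell fixes the cell pointwise and preserves each piece containing it. It acts on such a piece through a subgroup of a conjugate of $F$ or of a finite group $W_T$. The kernel of this action fixes a wall pointwise, and so is a pro-$p$ group. Hence the stabilizer is compact, and its order is prime to $\ell\geq7$ by Proposition~\ref{prop:cox}(a). The action is cocompact since that of $\Lambda$ is.

For every wall there is a non-trivial element of $G$ which is the identity on the side where $Z$ is attached, and agrees with a conjugate of a generator of $F$ on the other side. The wall can be chosen such that the first side contains any given finite subcomplex. Thus $G$ is not discrete.

An element acting trivially on $\caT$ preserves every wall. By Fact~\ref{fact:Xi} it is trivial on every copy of $Y$, and hence on every wall. As $Q$ acts freely on $Z$, it is the identity.
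\end{proof}

\begin{proof}[Proof of Theorem A]
By \eqref{eq:X}, Proposition~\ref{prop:G} and Fact~\ref{fact:crit} it remains to show that $G$ is simple. Let $J\neq1$ be a normal subgroup. Every vertex stabilizer has only infinite orbits on the incident edges of $\caT$. Hence $G$ fixes no end and preserves no proper subtree, and every half-tree contains a translate of every other half-tree.

If all elements of $J$ were elliptic, then $J$ would fix a vertex or a unique end. By normality, $J$ would act trivially on $\caT$ or $G$ would fix an end. Thus $J$ contains a hyperbolic element $h$.

For a half-tree $\caT'$ let $G(\caT')$ be the group of elements of $G$ which are trivial on all pieces outside $\caT'$. Choose $\caT'$ disjoint from the axis of $h$, and let $u\in G(\caT')$. The half-trees $h^n\caT'$ are pairwise disjoint, so the infinite product $v=\prod_{n\geq0}h^nuh^{-n}$ defines an element of $G$. Then
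\[
u=v\,h\,v^{-1}h^{-1}\in J.
\]
So $J$ contains $G(\caT')$, and hence the analogous group for every half-tree. The pointwise stabilizer of a wall is the product of two such groups, and therefore lies in $J$.

By Fact~\ref{fact:Xi}, $J$ contains the image of $\Xi$ in $G$, and in particular the images of $H$ and $H'$. As $Q\times F$ is the normal closure of $H$, it follows that $J$ contains the image of $\Lambda$. Every element of $G$ is the product of an element of $\Lambda$ and an element fixing a piece pointwise. Hence $J=G$.
\end{proof}

\section{Poincar\'e duality covers}
\label{s:covers}

\subsection{Hyperbolicity}
A compactly generated t.d.l.c. group is \emph{hyperbolic}, if it acts with compact open stabilizers and finitely many orbits on a connected, locally finite hyperbolic graph. A simplicial complex is \emph{flag-no-square}, if it is flag and every $4$-cycle has a chord. For discrete groups, statements like the following go back to \cite{MS}.

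\begin{prop}
\label{prop:hyp}
Let $\Gamma$ be a hyperbolic t.d.l.c. group acting geometrically and simplicially on a $3$-dimensional flag-no-square complex $\Sigma$. Let $(W,S)$ be the right-angled Coxeter system with nerve $\Sigma$. Then $W\rtimes\Gamma$, with $\Gamma$ as an open subgroup, is hyperbolic.
\end{prop}

\begin{proof}
The Cayley graph of $(W,S)$ is the $1$-skeleton of a $4$-dimensional $\mathrm{CAT}(0)$ cube complex, which need not be locally finite. Given four vertices, the hyperplanes separating two of them from the other two fall into three classes, and hyperplanes from different classes cross. A class with at least $5$ members contains two disjoint hyperplanes. It also contains every hyperplane between them, so we may choose them such that their carriers meet. Their labels are then distinct and non-adjacent in $\Sigma$. Crossing hyperplanes have adjacent labels, so two such classes would give a $4$-cycle without chord. Hence two of the classes have at most $4$ members, and the two largest distance sums in the four point condition differ by at most $8$. Thus the Cayley graph is hyperbolic.

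Consequently, a loop of length $m$ in this graph can be subdivided into $O(m)$ loops of bounded length (cf. \cite[III.H.2.7]{BH}). A trivial word of bounded length is reduced by a bounded number of commutations and cancellations. So there is a constant $c$ such that every loop of length $m$ bounds a disc diagram with at most $cm$ squares.

Add finitely many orbits of edges to the $1$-skeleton of $\Sigma$ to obtain a connected graph $\Omega$. It is hyperbolic, since $\Gamma$ is. Let $\Omega'$ be the graph obtained from $W\times\Omega$ by joining $(w,s)$ to $(ws,s)$ for all $w\in W$ and $s\in S$. Then $\Omega'$ is connected and locally finite, and $W\rtimes\Gamma$ acts on it with compact open stabilizers and finitely many orbits. Every square of the Cayley graph of $W$ lifts to an $8$-cycle in $\Omega'$.

Let $\gamma$ be a loop of length $n$ in $\Omega'$. Fill its projection to the Cayley graph by a diagram with at most $cn$ squares. Going around a vertex of the diagram which maps to $w$ gives a loop in $\{w\}\times\Omega$: each corner of a square contributes one edge, and each exterior corner contributes a segment of $\gamma$. These loops have total length at most $(4c+1)n$. As $\Omega$ is hyperbolic, they can be filled by $O(n)$ loops of bounded length. Together with one $8$-cycle for each square, this fills $\gamma$. Thus $\Omega'$ satisfies a linear isoperimetric inequality, and is hyperbolic (cf. \cite[III.H.2.9]{BH}).
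\end{proof}

\subsection{Graphs of profinite groups}
As in \cite[\S5.5]{CW}, the edge maps of a graph of profinite groups are open embeddings, and the vertex groups are open in its fundamental group.

\begin{thm}
\label{thm:retract}
Let $\Pi$ be the fundamental group of a finite graph of pro-$\caP(\ell)$ groups in which every edge group is subnormal in the adjacent vertex groups. Then there exists a hyperbolic Poincar\'e duality group of dimension $4$ over $k$ of the form
\[
\hG=\Lambda\rtimes\Pi,
\]
where $\Pi$ is open and $\Lambda$ is discrete and torsion-free. It acts geometrically on a contractible complex $X$ satisfying $H_c^\bullet(X)=k[4]$.
\end{thm}

\begin{proof}
The vertex groups have odd order, so they are prosoluble by the Feit-Thompson theorem. Hence each edge group is joined to each adjacent vertex group by a chain of subgroups, each normal of prime index in the next. Subdividing the edges along these chains does not change $\Pi$. So we may assume that every vertex group $\caA_v$ has an open normal subgroup $\caB_v$, of index $1$ or of prime index, such that every incident edge group is mapped onto $\caA_v$ or onto $\caB_v$.

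Let $N$ be a closed oriented hyperbolic $3$-manifold, and let $\Theta=\pi_1(N)$. Let $L_v$ be a $k$-acyclic $(\Theta\times\caA_v/\caB_v)$-manifold. It exists by Theorem~\ref{thm:L} if $\caB_v\neq\caA_v$, and otherwise we take $L_v=\tN$. The mapping cylinder $K_v$ of $f\colon L_v\to\tN$ is contractible, and by Lemma~\ref{lem:collapse} it is a pseudo-ball with boundary $L_v\sqcup\tN$. The group $\Gamma_v=\Theta\times\caA_v$ acts geometrically on $K_v$. Every point of $L_v$ has stabilizer $\caB_v$, and every point of $\tN$ has stabilizer $\caA_v$.

Replace each $\caA_v$ by $\Gamma_v$, keep the edge groups, and let $\Gamma$ be the new fundamental group. It is hyperbolic, since its vertex groups are hyperbolic and its edge groups are compact. The inclusions $\caA_v\to\Gamma_v$ and the projections $\Gamma_v\to\caA_v$ exhibit $\Pi$ as an open retract of $\Gamma$. The kernel $\Lambda_0$ of the retraction is discrete. It meets each $\Gamma_v$ in $\Theta$, and is therefore torsion-free.

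For every oriented edge $e$ with origin $v$ choose a $3$-simplex $D_e$ in a component of $\partial K_v$ whose points have the edge group of $e$ as their stabilizer. After subdividing, we may assume that these simplices embed disjointly into $\partial K_v/\Gamma_v$. The translates of $D_e$ then correspond to the edges above $e$ at a lift of $v$ in the Bass-Serre tree of $\Gamma$. Identify $D_e$ with $D_{\bar e}$; the edge group acts trivially on both. This gives a tree $K$ of copies of the $K_v$ with a geometric action of $\Gamma$. By Lemma~\ref{lem:tree}, $K$ is a contractible pseudo-ball.

The stabilizer of a point of $\Sigma=\partial K$ fixes a neighbourhood of this point in $\Sigma$. Hence $\Sigma\to\Sigma/\Gamma$ is a covering of a closed $3$-manifold. By a theorem of P.~Przytycki and J.~\'Swi\k{a}tkowski, every $3$-dimensional simplicial complex has a flag-no-square subdivision (cf. \cite[Prop.~2.13]{PS}). Choose one for $\Sigma/\Gamma$, and lift it to $\Sigma$. The lift is flag-no-square, since cliques and $4$-cycles project injectively and the simplices filling their images lift. Let $(W,S)$ be the right-angled Coxeter system with nerve $\Sigma$. By Lemma~\ref{lem:refl}, $X=\caU(W,K)$ is contractible and $H_c^\bullet(X)=k[4]$.

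Let $W_0$ be the kernel of the canonical map $W\to(\Z/2\Z)^{S/\Gamma}$. It is $\Gamma$-invariant and has finite index. The vertices of a simplex lie in distinct orbits, so $W_0$ meets every finite $W_T$ trivially and is torsion-free. Put
\[
\hG=W_0\rtimes\Gamma,\qquad\Lambda=W_0\rtimes\Lambda_0.
\]
Then $\hG=\Lambda\rtimes\Pi$ acts geometrically on $X$, and each cell stabilizer is conjugate to some $\caA_v$ or $\caB_v$. The claim follows from Fact~\ref{fact:crit} and Proposition~\ref{prop:hyp}.
\end{proof}

\begin{proof}[Proof of Theorem B]
We use a generalized presentation in the sense of \cite[\S5.7]{CW}. Let $\caO$ be an open pro-$\caP(\ell)$ subgroup, and write $G=\langle\,\caO,s_1,\ldots,s_r\,\rangle$. For each $i$ choose open normal subgroups $C_i$ and $C_i'$ of $\caO$ with $C_i'\subseteq s_iC_is_i^{-1}\subseteq\caO$, and put $A_i=s_i^{-1}C_i's_i$. Then $A_i$ is normal in $C_i$, so both $A_i$ and $s_iA_is_i^{-1}$ are subnormal in $\caO$. Thus Theorem~\ref{thm:retract} applies to
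\[
\Pi=\langle\,\caO,t_1,\ldots,t_r\mid t_iat_i^{-1}=s_ias_i^{-1}\ \text{for $a\in A_i$}\,\rangle.
\]
The canonical map $\Pi\to G$ is continuous, open, surjective, and injective on $\caO$. Its kernel acts freely on the Bass-Serre tree, and so is a free group. Hence the kernel of $\hG\to\Pi\to G$ is torsion-free. It is discrete, as it meets the open subgroup $\caO$ trivially.
\end{proof}

\subsection{A uniform lattice and its boundary}
We use the following theorem of M.~Bestvina (cf. \cite[Thm.~2.8]{Be}, and \cite{BM}): the boundary of a discrete torsion-free hyperbolic group which is a Poincar\'e duality group of dimension $n$ over $\F_\ell$ is an $\F_\ell$-homology manifold of dimension $n-1$.

\begin{proof}[Proof of Corollary C]
Colour the edges of the $2p$-regular tree by two disjoint copies of $\Z/p\Z$ such that each colour occurs once at every vertex. Let $\Pi$ be the group of automorphisms which preserve the bipartition and permute the colours at each vertex by an element of $\Z/p\Z\times\Z/p\Z$ (cf. \cite{BuM}). It is the fundamental group of a finite graph of pro-$p$ groups, and it has no non-trivial compact normal subgroup. Its colour-preserving elements form a free uniform lattice $\Pi_0$.

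An element fixing a vertex $o$ amounts to an arbitrary choice of one element of $\Z/p\Z$ for each connected component of each of the two colour classes. The paths from $o$ which alternate between the two classes, starting with the first, form a rooted $p$-ary tree. Allowing non-trivial choices only on components containing an edge of this tree, one obtains a closed subgroup isomorphic to the infinitely iterated wreath product of $\Z/p\Z$. A second countable pro-$p$ group has a descending chain of open subgroups with successive indices $p$ and trivial intersection. Its action on the tree of cosets embeds it into this wreath product, and hence into $\Pi$.

Open subgroups of pro-$p$ groups are subnormal. Let $\hG=\Lambda\rtimes\Pi$ and $X$ be given by Theorem~\ref{thm:retract}. A compact normal subgroup of $\hG$ meets $\Lambda$ trivially and has trivial image in $\Pi$, so it is trivial. The torsion-free uniform lattice $\Lambda\rtimes\Pi_0$ is hyperbolic and acts freely and cocompactly on $X$. Hence it is a Poincar\'e duality group of dimension $4$ over $\F_\ell$. It acts geometrically on a connected locally finite graph whose automorphism group contains $\hG$ as a closed subgroup, so it is not graphically discrete.

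The boundary of the lattice is the boundary of $\hG$. The group $\hG$ acts continuously on it, and properly on the space of distinct triples. The kernel of this action is therefore compact, and hence trivial. Bestvina's theorem completes the proof.
\end{proof}

The hypothesis on the primes entered through Fact~\ref{fact:idem}, which fails over $\Q$ and for $p=2$. This leaves the following questions open.

\begin{ques}
\label{q:Q}
Is every t.d.l.c. Poincar\'e duality group over $\Q$ compact-by-discrete?
\end{ques}

\begin{ques}
Let $\ell$ be odd. Is every Poincar\'e duality group over $\F_\ell$ with an open pro-$2$ subgroup compact-by-discrete?
\end{ques}

\end{document}
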